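\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\hR}{\mathfrak h^*_{\mathbb R}}
\newcommand{\gt}{\tilde{\mathfrak g}}
\newcommand{\Nt}{\tilde{\mathcal N}}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\JJ}{\mathcal J}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\Ce}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\ca}{\check\alpha}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\grb}{\overline{\operatorname{gr}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
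\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}

\title[Hodge filtrations and the affine Hecke category]
{Hodge filtrations and the coherent realization of the affine Hecke category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Equivariant coherent sheaves on the Steinberg variety of a complex semisimple group $G$ arise in two ways: as associated graded sheaves of Hodge filtrations on Harish-Chandra modules, and, through Bezrukavnikov's equivalence, from constructible sheaves on the affine flag variety of the Langlands dual group. We prove that the two constructions agree at every real infinitesimal character. After conjugation by explicit Wakimoto sheaves, the associated graded functor becomes an equivalence onto the perverse sheaves attached to a finite parabolic subgroup of the affine Weyl group. The integral case is a conjecture of Bezrukavnikov. As a consequence, the Hodge filtration of each irreducible module is determined by an intersection cohomology sheaf on the dual side.
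\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of the result}

\subsection{Two sources of sheaves on the Steinberg variety}
Let $G$ be a simply connected complex semisimple group with flag variety $\BB$, and let $\check G$ be its Langlands dual. Bezrukavnikov \cite{B} identifies the derived category of Iwahori-constructible sheaves on the affine flag variety of $\check G$ with the derived category of $G$-equivariant coherent sheaves on the Steinberg variety of $G$. (The letters $G$ and $\check G$ have the opposite meaning in \cite{B}.)

Such coherent sheaves also appear in the representation theory of $G$ itself. A Harish-Chandra bimodule localizes to a twisted $\DD$-module on $\BB\times\BB$. If the module is irreducible and the twist is real, Saito's theory gives it a Hodge filtration, whose associated graded lives on the Steinberg variety. This filtration detects unitarity \cite{DV}.

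It is conjectured in \cite[Conjecture 56]{B} that for integral twists the two constructions coincide. That conjecture involves only the finite flag variety of $\check G$. We prove it and extend it to all real twists, where the affine flag variety enters in an essential way. The twist is a point in an apartment of the building of $\check G((t))$, and the Hodge modules with this twist see the stabilizer of that point.

\subsection{Statement of the result}

\subsubsection{The constructible side}
Let $\h$ be the abstract Cartan algebra of $G$, $\Lambda$ the weight lattice, $\rho$ the half-sum of the positive roots, and $W_f$ the Weyl group. The group $W=W_f\ltimes\Lambda$ acts on $\hR=\Lambda\otimes\mathbb R$. We write $t_\nu$ for translation by $\nu$, and $\bar w$ for the image of $w\in W$ in $W_f$.

By a \emph{hyperplane} we mean one of the form $\{\ca=n\}$ with $\alpha>0$, $n\in\mathbb Z$. Its \emph{positive side} is $\{\ca>n\}$. The base alcove is
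$$A_0=\{-1<\ca<0\ \text{ for all }\alpha>0\},$$
and $\ell(w)$ is the number of hyperplanes separating $A_0$ from $wA_0$. This agrees with \cite[\S2.1]{B}, where a dominant $t_\nu$ is the shortest element of $t_\nu W_f$.

Let $\Fl$ be the affine flag variety of $\check G$, $I$ the Iwahori subgroup and $I^0$ its pro-unipotent radical. Sheaves have complex coefficients. We use the following categories:
\begin{itemize}
\item the $I^0$-equivariant derived category $D$ of $\Fl$, with perverse heart $\PP$;
\item the $I$-equivariant derived category $D_{II}$, which acts on $D$ on the right;
\item the free-monodromic category $\hat D$, which acts on $D$ on the left.
\end{itemize}
The orbit $\Fl_w$, $w\in W$, gives the standard, costandard and simple objects $j_{w!}$, $j_{w*}$, $IC_w$. For $x\in W$ the \emph{Wakimoto sheaf} is
\begin{equation}\label{Jdef}
J_x=j_{t_{-\nu}!}*j_{t_\nu x*}\in D_{II},\qquad \nu\in\Lambda\text{ sufficiently dominant}.
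\end{equation}
The same formula with free-monodromic objects defines $\JJ_x\in\hat D$. Both $J_x$ and $\JJ_x$ are invertible.

For $\kappa\in\overline{A_0}$ let $W_\kappa$ be its stabilizer in $W$. It is the semidirect product of a finite standard parabolic subgroup and a group of elements of length zero. Let $\PP_\kappa\subset\PP$ consist of the sheaves supported on the closed subvariety $\bigcup_{v\in W_\kappa}\Fl_v$.

\subsubsection{The coherent side}
Fix an invariant form identifying $\g$ with $\g^*$. Let $\gt\to\g$ be the Grothendieck--Springer map and $\Nt=T^*\BB\subset\gt$. Put $St'=\gt\times_\g\Nt$. The line bundle $\OO(\nu)$ on $\BB$ is semi-ample when $\nu$ is dominant. We denote by
$$\Psi:D\xrightarrow{\ \sim\ }D^b(\Coh^G(St'))$$
the equivalence of \cite[Theorem 1]{B}.

\subsubsection{The Hodge side}
For $\la\in\hR$ let $\DD_\la$ be the sheaf of differential operators on the formal line bundle $\OO(\la-\rho)$. It is a quotient of the universal sheaf $\tilde\DD$, which contains $S(\h)$ in its center and has associated graded $\OO_{\gt}$.

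For $\la,\mu\in\hR$ let $\CC^{\la,\mu}$ be the category of $G$-equivariant coherent $\tilde\DD\boxtimes\DD_{-\mu}$-modules on $\BB\times\BB$ on which $\h\subset\tilde\DD$ acts with generalized eigenvalue $\la$. Let $\MM^{\la,\mu}$ be the corresponding category of complex mixed Hodge modules, see \S\ref{hodge}. The Hodge filtration gives an exact functor
$$\gr:\MM^{\la,\mu}\to\Coh^G(St').$$
We disregard the grading on $\gr M$.

The simple objects of $\CC^{\la,\mu}$ are indexed by the elements $w\in W$ with $w\mu=\la$. We denote the standard, costandard and simple modules by $\Delta_w^\mu$, $\nabla_w^\mu$, $L_w^\mu$. They are supported on the closure of the $G$-orbit labelled by $\bar w$, and all three lift to Hodge modules.

Suppose $\la\in W\mu$; otherwise the category is zero. Choose $\kappa\in\overline{A_0}$ and $x,y\in W$ such that, for small $\epsilon>0$,
\begin{equation}\label{xy}
x\kappa=\la,\qquad y\kappa=\mu,\qquad \la-\epsilon\rho\in xA_0,\qquad \mu-\epsilon\rho\in yA_0 .
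\end{equation}
This is possible because the stabilizer of a point acts transitively on the alcoves around it. The elements $w$ with $w\mu=\la$ are then exactly the $xvy^{-1}$ with $v\in W_\kappa$.

\subsubsection{The theorems}

\begin{Thm}\label{main}
There is an equivalence of abelian categories $\Upsilon:\CC^{\la,\mu}\to\PP_\kappa$ and an isomorphism, functorial in $M\in\MM^{\la,\mu}$,
\begin{equation}\label{mainiso}
\gr M\cong\Psi\bigl(\JJ_x*\Upsilon(M)*J_y^{-1}\bigr).
\end{equation}
For $w=xvy^{-1}$ the functor $\Upsilon$ sends $\Delta^\mu_w$, $\nabla^\mu_w$, $L^\mu_w$ to $j_{v!}$, $j_{v*}$, $IC_v$ respectively.
\end{Thm}

Here $\Upsilon$ is applied to the $\DD$-module underlying $M$.

For $\la=\mu=0$ we take $\kappa=0$ and $x=y=1$. Then $\CC^{0,0}$ and $\PP_0$ are the categories of perverse sheaves, constant along Bruhat cells, on the flag varieties of $G$ and $\check G$. Soergel's equivalence $\Sigma:\CC^{0,0}\to\PP_0$ is recalled in \S\ref{integral}.

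\begin{Thm}\label{conj}
For $M\in\MM^{0,0}$ there is a functorial isomorphism $\gr M\cong\Psi(\Sigma(M))$.
\end{Thm}

This is \cite[Conjecture 56]{B}. The factor $\OO(-\rho)$ in that statement is absorbed by our normalization of $\DD_0$.

\begin{Cor}\label{conseq}
Let $w=xvy^{-1}$, $L=L^\mu_w$, and $\FF_w=\JJ_x*IC_v*J_y^{-1}$.

a) For $M,N\in\MM^{\la,\mu}$ and all $i$,
$$\Ext^i_{\CC^{\la,\mu}}(M,N)\cong\Ext^i_{\Coh^G(St')}(\gr M,\gr N).$$

b) Up to a shift of indices, the Hodge filtration is the only $G$-stable good filtration on $L$ whose associated graded is isomorphic to $\Psi(\FF_w)$.

c) Suppose $\la$ and $-\mu$ are dominant. For every finite dimensional $G$-module $V$,
$$\Hom_G\bigl(V,\gr\Gamma(L)\bigr)\cong\Hom_D(\Xi'*Z_V,\FF_w),$$
and $\Hom_D(\Xi'*Z_V,\FF_w[i])=0$ for $i\ne0$. Here $Z_V$ is Gaitsgory's central sheaf and $\Xi'$ is the projective cover of $IC_1$ in $\PP_0$.
\end{Cor}

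Every irreducible Harish-Chandra bimodule with real infinitesimal character has the form $\Gamma(L)$ with $\la,\mu$ as in (c).

\subsection{Earlier work}
Tanisaki \cite{T} showed that for integral twists $\gr$ maps the Grothendieck group of Hodge modules to the affine Hecke algebra compatibly with convolution. Hodge filtrations on untwisted standard modules are the subject of forthcoming work announced in \cite[Example 57]{B} and in the introduction to \cite{DV}.

The closest results are those of Davis and Vilonen \cite{DV} and of Davis and Mason-Brown \cite{DMB}. The first paper computes the Hodge filtration on the big projective module and proves that $\gr$ is semicontinuous in the twist. The second constructs filtered intertwining functors, describes how the rank one kernels depend on the twist, and obtains an action of the affine Hecke algebra on a Grothendieck group. Theorem \ref{conj} is deduced here quite quickly from \cite[Theorem 1.5]{DV} and Soergel's work. Our Lemma \ref{rankone} is an elementary case of the semicontinuity studied in these two papers. The new point of Theorem \ref{main} is the identification, for all modules and morphisms and at every real twist, with sheaves on the dual affine flag variety.

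Abstract equivalences between blocks of category $O$ with isomorphic integral Weyl groups go back to Soergel \cite{So}; see also \cite{LY}. We use only the integral case. The objects $J_x$ come from \cite{AB}, and their description by galleries follows \cite{BM}. The use of Hodge structures on projective objects in \S\ref{ext} is modelled on \cite{BGS} and \cite{AK}.

The scope of the result is limited in two ways. It uses the equivalence of \cite{B} and does not replace it. It also realizes by Hodge modules only the subcategories $\PP_\kappa$ and their Wakimoto translates, not every $IC_w$. These subcategories do contain generators of the affine Hecke category, and by \cite{L} they meet every two-sided cell.

\subsection{Description of the strategy}
In \S\ref{ext} we extend $\gr$ to an exact functor on all of $\CC^{\la,\mu}$, so that it can be compared with functors that know nothing about Hodge structures. In \S\ref{integral} we prove Theorem \ref{conj} by showing that an exact functor on $\CC^{0,0}$ is determined by its value on the big projective.

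In \S\ref{standard} we move the twist. Each hyperplane crossed contributes a standard or a costandard object on $\Fl$, according to the direction of crossing. This computes $\gr$ of all standard and costandard modules. Since these form dual exceptional collections, Theorem \ref{main} follows (\S\ref{equiv}). The consequences are collected in \S\ref{further}.

\section{Notations and recollections}

\subsection{The equivalence $\Psi$}
We regard objects of $D_{II}$ as objects of $D$ by forgetting equivariance. The symbol $*$ also denotes composition of kernels on $\Nt\times\Nt$. We need the following facts from \cite{B}.

\begin{enumerate}
\item[(B1)] We have $j_{w*}*j_{w'*}\cong j_{ww'*}$ if $\ell(ww')=\ell(w)+\ell(w')$, and $j_{w*}^{-1}\cong j_{w^{-1}!}$. The objects $j_{w*}*j_{w'!}$ are perverse. For $\FF\in D_{II}$ we have $\JJ_x*\FF\cong J_x*\FF$ in $D$. See \cite[\S\S3.2--3.3]{B}.

\item[(B2)] There is a monoidal equivalence from $D_{II}$ to equivariant coherent complexes on the derived fiber product of $\Nt$ with itself over $\g$. Followed by direct image to $St'$, it gives $\Psi$. See \cite[Theorem 1, \S9.3]{B}.
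\end{enumerate}

Following the equivalence in (B2) by direct image to $\Nt\times\Nt$ gives a functor
$$\psi:D_{II}\to D^b(\Coh^G(\Nt\times\Nt))$$
that takes convolution to composition of kernels. The objects $\psi(\FF)$ and $\Psi(\FF)$ have the same direct image in $\gt\times\Nt$. Direct image under a closed embedding is exact and is fully faithful on sheaves. Hence \emph{if one of $\psi(\FF)$, $\Psi(\FF)$ is a sheaf, then so is the other, and it is the same sheaf}. We use this without further comment.

\begin{enumerate}
\item[(B3)] For $\nu\in\Lambda$, the object $\psi(J_{t_\nu})$ is the line bundle $\OO(\nu)$ on the diagonal \cite[Lemmas 6, 43]{B}.

\item[(B4)] The functor $\Psi$ restricts to an exact functor $\PP_0\to\Coh^G(St')$ \cite[Corollary 42(a)]{B}. We have $\Psi(\Xi'*Z_V)\cong V\otimes\OO_{St'}$, in particular $\Psi(\Xi')\cong\OO_{St'}$. The logarithm of left monodromy goes to multiplication by linear functions pulled back along $St'\to\gt\to\h^*$. See \cite[\S\S4.4, 6]{B}.
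\end{enumerate}

\subsection{The category $\CC^{\la,\mu}$}\label{cat}
Let $U\subset B\subset G$ be a Borel subgroup and its unipotent radical. For $u\in W_f$ let $O_u\subset\BB\times\BB$ be the $G$-orbit of $(B,uBu^{-1})$. It carries an equivariant $\DD_\la\boxtimes\DD_{-\mu}$-connection of rank one exactly when $\la-u\mu\in\Lambda$, and this connection is then unique. Put $w=t_{\la-u\mu}u$. The $!$-extension, $*$-extension and minimal extension of this connection are $\Delta^\mu_w$, $\nabla^\mu_w$, $L^\mu_w$.

Restriction to the fiber over a point of $G/U$ identifies $\CC^{\la,\mu}$ with a direct factor of the category of $U$-equivariant $\DD_{-\mu}$-modules on $\BB$. It is therefore a highest weight category \cite[\S\S3.2--3.3]{BGS}. In particular it has a projective generator, and
\begin{equation}\label{orth}
\Ext^i(\Delta^\mu_w,\nabla^\mu_{w'})=
\begin{cases}\Ce&\text{if }w=w',\ i=0,\\ 0&\text{otherwise.}\end{cases}
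\end{equation}
The subcategory $D^{\le0}$ of its bounded derived category is generated under extensions by the $\Delta^\mu_w[n]$, $n\ge0$. Likewise $D^{\ge0}$ is generated by the $\nabla^\mu_w[-n]$, $n\geq 0$. The analogue of \eqref{orth} holds for $j_{v!}$, $j_{v*}$ in $D$.

\subsection{Hodge modules}\label{hodge}
We work with complex mixed Hodge modules \cite{Sa1,Sa2,SS}, in the twisted and monodromic form described in \cite[\S2]{DV}.

Objects of $\CC^{\la,\mu}$ are the same as certain $G$-equivariant monodromic $\DD$-modules on $Y=G/U\times G/U$. Let $\tilde\CC^{\la,\mu}\supset\CC^{\la,\mu}$ be the category in which the second twist is also only a generalized eigenvalue. The two categories have the same simple objects. Since $H^1(G,\Ce)=0$, the larger one is closed under extensions among regular holonomic $\DD_Y$-modules.

By definition $\MM^{\la,\mu}$ consists of the mixed Hodge modules on $Y$ whose underlying $\DD$-module lies in $\CC^{\la,\mu}$. The rank one connections of \S\ref{cat} are unitary, so $\Delta^\mu_w$, $\nabla^\mu_w$, $L^\mu_w$ lift to $\MM^{\la,\mu}$. Changing the Hodge structure on the connection does not change the ungraded sheaf $\gr$.

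We use three standard properties.

\begin{enumerate}
\item[(H1)] Let $M$ be a Hodge module whose underlying $\DD$-module lies in $\tilde\CC^{\la,\mu}$. Its Hodge filtration is stable under $G$ and under both tori, so it descends to $\BB\times\BB$. The nilpotent parts $n_h$, $n_h'$ of the two actions of $h\in\h$ are morphisms of Hodge modules $M(1)\to M$. On the associated graded they act as multiplication by the function $h$ on the first and second copy of $\gt$. See \cite[\S2]{DV} and \cite{TS}.

\item[(H2)] For Hodge modules $M,N$ on $Y$ there is a complex of mixed Hodge structures $R\uHom(M,N)$ lifting $R\Hom_{\DD_Y}(M,N)$. Morphisms $H\to R\uHom(M,N)$ correspond to morphisms $H\otimes M\to N$ in the derived category of Hodge modules. Mixed Hodge structures form a category of homological dimension one.

\item[(H3)] Morphisms are strict for the Hodge filtration. The functor $\gr$ commutes with external products, non-characteristic inverse images and proper direct images; for the last this is Saito's strictness theorem.
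\end{enumerate}

On the second factor we change the sign of covectors. The associated graded of an object of $\MM^{\la,\mu}$ is then a sheaf on $St'\subset\gt\times\Nt$.

\section{Extending $\gr$ to $\DD$-modules}\label{ext}

In this section $\la,\mu$ are fixed and omitted from the notation.

\begin{Lem}\label{lift}
Some projective generator $P$ of $\CC$ lifts to $\MM$.
\end{Lem}

\begin{proof}
Put $Q_1=\bigoplus_wL_w$. Define $Q_{n+1}$ as the universal extension
$$0\to\bigoplus_wE_w^*\otimes L_w\to Q_{n+1}\to Q_n\to0,\qquad E_w=\Ext^1_{\DD_Y}(Q_n,L_w).$$
Then $Q_n$ is the projective cover of $Q_1$ among the objects of $\tilde\CC$ of Loewy length at most $n$.

Suppose $Q_n$ has been lifted to a Hodge module. By (H2) the complex $R\uHom(Q_n,L_w)$ is the sum of its cohomology objects. So there is a morphism $E_w[-1]\to R\uHom(Q_n,L_w)$ inducing the identity on $H^1$. It corresponds to a morphism $Q_n\to E_w^*\otimes L_w[1]$ lifting the universal extension class. Hence $Q_{n+1}$ lifts, and by induction all the $Q_n$ lift.

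The largest quotient of $Q_n$ lying in $\CC$ is the quotient by the images of the operators $n'_h$. By (H1) it is a Hodge module. Loewy lengths in $\CC$ are bounded, so for large $n$ this quotient is a projective generator of $\CC$.
\end{proof}

\begin{Prop}\label{grbar}
There is an exact faithful functor $\grb:\CC\to\Coh^G(St')$ with a functorial isomorphism $\grb M\cong\gr M$ for $M\in\MM$. It sends the endomorphism $n_h$ of any object to multiplication by the function $h$.
\end{Prop}

\begin{proof}
For a mixed Hodge structure $H$, Deligne's splitting gives an isomorphism $\gr^FH\cong H$. It is functorial and compatible with tensor products. Hence $\gr(H\otimes M)\cong H\otimes\gr M$ for $M\in\MM$.

Fix $P$ as in Lemma \ref{lift}. By (H2), $A=\End_\CC(P)$ is an algebra in mixed Hodge structures, and the action $A\otimes P\to P$ is a morphism in $\MM$. So $A\cong\gr^FA$ acts on $\gr P$. For $M\in\CC$ set
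$$\grb M=\Hom_\CC(P,M)\otimes_A\gr P .$$

Let $M\in\MM$. Then $H=\Hom_\CC(P,M)$ is a right $A$-module in mixed Hodge structures, and the bar complex
$$\cdots\to H\otimes A\otimes P\to H\otimes P\to M\to0$$
is a complex in $\MM$. It is exact, because $\Hom_\CC(P,-)$ turns it into the bar resolution of $H$. Applying the exact functor $\gr$ gives
$$H\otimes_A\gr P\cong\gr M,\qquad\Tor^A_i(H,\gr P)=0\quad(i>0).$$
The first isomorphism is functorial in $M$.

Every simple object of $\CC$ lifts to $\MM$. By induction on length, the vanishing of $\Tor_1$ therefore holds for all $M\in\CC$, so $\grb$ is exact. It kills no simple object, so it is faithful.

Finally, $\grb(n_h)$ is induced by the action on $\gr P$ of the central element $n_h\in A$. By (H1) this element comes from a morphism of Hodge structures $\Ce(1)\to A$. It is thus compatible with Deligne's splitting, and it acts on $\gr P$ as the function $h$.
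\end{proof}

\section{The integral case}\label{integral}

\subsection{The big projective}
Let $\Xi\in\CC^{0,0}$ be the projective cover of the simple module supported on the diagonal. We recall the following results of Soergel \cite{So}; see \cite{BBM} for the geometric form.

\begin{enumerate}
\item[(S1)] The algebra $\End(\Xi)$ is generated by the $n_h$, $h\in\h$.

\item[(S2)] The object $\Xi$ is injective. Every projective $P$ fits into an exact sequence $0\to P\to\Xi^{\oplus a}\to\Xi^{\oplus b}$.

\item[(S3)] Given a $W_f$-equivariant identification of the Cartan algebras of $G$ and $\check G$, there is an equivalence $\Sigma:\CC^{0,0}\to\PP_0$ intertwining the two actions by logarithms of monodromy. It sends $\Delta^0_u$, $\nabla^0_u$, $\Xi$ to $j_{u!}$, $j_{u*}$, $\Xi'$.
\end{enumerate}

In (S3) we use the identification given by our invariant form. Its sign is chosen so that $n_h$ matches the monodromy operator that corresponds to the function $h$ in (B4).

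Davis and Vilonen \cite[Theorem 1.5]{DV} prove the following. The pro-projective cover $\tilde\Xi$ of the same simple module in $\tilde\CC^{0,0}$ has a Hodge structure for which $\gr\tilde\Xi\cong\OO_{\gt\times_\g\gt}$.

The module $\Xi$ is the quotient of $\tilde\Xi$ by the images of the $n'_h$. By (H1) and exactness of $\gr$, we get
\begin{equation}\label{grXi}
\grb\,\Xi\cong\OO_{St'} .
\end{equation}

\subsection{Rigidity of exact functors}

\begin{Lem}\label{rigid}
Let $F,F'$ be exact linear functors from $\CC^{0,0}$ to an abelian category. Every isomorphism $F(\Xi)\cong F'(\Xi)$ commuting with $\End(\Xi)$ extends uniquely to an isomorphism $F\cong F'$.
\end{Lem}

\begin{proof}
The hypothesis identifies $F$ and $F'$ on the full subcategory of finite sums of copies of $\Xi$.

Let $P$ be projective, and choose a sequence as in (S2). Both $F(P)$ and $F'(P)$ are kernels of the map induced by $\Xi^{\oplus a}\to\Xi^{\oplus b}$, so we get an isomorphism $F(P)\cong F'(P)$. Since $\Xi$ is injective, every morphism between projectives extends to a morphism between such sequences. The isomorphism is therefore independent of choices and natural in $P$.

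An isomorphism of right exact functors on projective objects extends uniquely to the whole category. Uniqueness at the first step holds because $F'(P)\to F'(\Xi^{\oplus a})$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conj}]
The functors $\grb$ and $\Psi\circ\Sigma$ from $\CC^{0,0}$ to $\Coh^G(St')$ are exact, by Proposition \ref{grbar} and (B4). By \eqref{grXi} and (B4), both send $\Xi$ to $\OO_{St'}$. Both send $n_h$ to multiplication by $h$. By (S1) and Lemma \ref{rigid}, they are isomorphic.
\end{proof}

In particular, for a simple reflection $s\in W_f$,
\begin{equation}\label{gens}
\gr\nabla^0_s\cong\psi(j_{s*}),\qquad\gr\Delta^0_s\cong\psi(j_{s!}).
\end{equation}

\section{Standard modules with real twist}\label{standard}

\subsection{Wakimoto sheaves and galleries}
Call a pair $(z,z')$ of elements of $W$ \emph{ascending} if $z'A_0$ lies on the positive side of every hyperplane separating it from $zA_0$. This property is preserved when both elements are multiplied on the left by a translation. The pair $(1,z)$ is ascending if $z=t_\eta$ with $\eta$ dominant, or if $zA_0$ lies in the dominant chamber.

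Suppose $(1,z)$ and $(z,z')$ are ascending. No hyperplane then separates $zA_0$ from both $A_0$ and $z'A_0$, so $\ell(z')=\ell(z)+\ell(z^{-1}z')$. By (B1),
\begin{equation}\label{asc}
j_{z'*}\cong j_{z*}*j_{z^{-1}z'*}.
\end{equation}
Applied to the pair $(t_\eta,t_\eta t_\nu x)$ with $\eta$ dominant, this shows that \eqref{Jdef} does not depend on $\nu$.

\begin{Lem}\label{wak}
a) $J_{t_\nu z}\cong J_{t_\nu}*J_z$ for all $\nu\in\Lambda$, $z\in W$.

b) If $(z,zv)$ is ascending, then $J_{zv}\cong J_z*j_{v*}$.

c) Let $s$ be the reflection in a simple root $\alpha$. If $zA_0$ lies in the strip $\{-1<\ca<0\}$, then $J_{sz}\cong j_{s*}*J_z$.
\end{Lem}

\begin{proof}
Part (a) follows from \eqref{Jdef}. Part (b) is \eqref{asc} for the pair $(t_\nu z,t_\nu zv)$ with $\nu$ sufficiently dominant.

For (c), note that the strip is convex and contains $A_0$. Choose a gallery inside it from $A_0$ to $zA_0$, that is, an expression $z=s_1\cdots s_n\omega$ with $s_i$ simple reflections of $W$ and $\ell(\omega)=0$. By (b),
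$$J_z\cong j_{s_1*}^{\pm1}*\cdots*j_{s_n*}^{\pm1}*j_{\omega*},$$
where the signs record the directions of crossing.

The gallery crosses no hyperplane $\{\ca=n\}$, and $s$ permutes the positive roots other than $\alpha$. So the reflected gallery, from $sA_0$ to $szA_0$, has the same signs. This gives $J_{sz}\cong J_s*J_z$. The pair $(1,s)$ is ascending, so $J_s\cong j_{s*}$.
\end{proof}

\subsection{Convolution}
Let $M$ be a $G$-equivariant Hodge module over $\DD_\la\boxtimes\DD_{-\mu}$. Let $N$ be a twisted Hodge module on $\BB\times Z$, with twist $\mu$ along $\BB$; here $Z$ is $\BB$ or a point.

Restrict $M\boxtimes N$ to the locus where the two middle copies of $\BB$ coincide. The twist along the middle factor becomes
$$\OO(-\mu-\rho)\otimes\OO(\mu-\rho)=\omega_\BB .$$
So the restriction is a right $\DD$-module in that variable, and we can take its direct image along the middle factor. Denote the resulting complex by $M\star N$.

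\begin{Lem}\label{conv}
a) For all $i$ we have $\gr H^i(M\star N)\cong H^i(\gr M*\gr N)$. The isomorphism is $G$-equivariant if $N$ is.

b) If $u,u'\in W_f$ and $\ell(uu')=\ell(u)+\ell(u')$, then
$$\Delta^{u'\mu}_u\star\Delta^\mu_{u'}\cong\Delta^\mu_{uu'},\qquad\nabla^{u'\mu}_u\star\nabla^\mu_{u'}\cong\nabla^\mu_{uu'},$$
up to tensoring with a one-dimensional Hodge structure.
\end{Lem}

\begin{proof}
a) The characteristic variety of $M$ lies in $\Nt\times_\g\Nt$. The moment map is injective on each cotangent space of $\BB$. So this variety contains no covector $(0,\xi)$ with $\xi\ne0$, and the restriction above is non-characteristic.

We may thus apply (H3) at each step. On associated graded sheaves, the restriction adds the two middle covectors. The direct image restricts, in the derived sense, to the locus where their sum is zero, and then pushes forward. With our sign convention this is the composition of kernels. No line bundle intervenes, since the module is already a right module in the middle variable.

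b) The projection $O_u\times_\BB O_{u'}\to O_{uu'}$ is an isomorphism. For $!$-extensions the claim follows by base change. The $*$- and $!$-restrictions agree up to shift and Tate twist in the non-characteristic case, so the dual argument applies to $*$-extensions.
\end{proof}

Tensoring with $\OO(\nu,\nu')$, $\nu,\nu'\in\Lambda$, sends $\nabla^\mu_w$ to $\nabla^{\mu-\nu'}_{t_\nu wt_{\nu'}}$. By (B3),
\begin{equation}\label{twist}
\gr\nabla^{\mu-\nu'}_{t_\nu wt_{\nu'}}\cong\psi(J_{t_\nu})*\gr\nabla^\mu_w*\psi(J_{t_{\nu'}}).
\end{equation}
The same formula holds for $\Delta$.

\subsection{Rank one}
Let $s$ be the reflection in a simple root $\alpha$. Let $\mu\in\hR$ and $m=\ca(\mu)$.

\begin{Lem}\label{rankone}
If $-1<m\le0$, then $\gr\nabla^\mu_s\cong\psi(j_{s*})$. If $0\le m<1$, then $\gr\Delta^\mu_s\cong\psi(j_{s!})$.
\end{Lem}

\begin{proof}
By \eqref{gens} it suffices to show that each sheaf is independent of $\mu$ in the given range.

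The closure $X$ of $O_s$ is a $\mathbb P^1$-bundle over $\BB$, and $E=X\setminus O_s$ is the diagonal, a smooth divisor. For $\mu\in\Lambda$ we have
$$\OO(s\mu,-\mu)|_X\cong\OO_X(E)^{-m}.$$
Indeed, both sides have degree $-m$ on the fibers, and both restrict to $\OO(-m\alpha)$ on $E$. By linearity the same identification of twists holds for real $\mu$.

Put $t=-m$. Let $f$ be the canonical section of $\OO_X(E)$ and $j:O_s\to X$ the embedding. Then $\nabla^\mu_s$ and $\Delta^\mu_s$ are the direct images under $X\to\BB\times\BB$ of
$$\OO(-\rho,-\rho)\otimes j_*f^t\qquad\text{and}\qquad\OO(-\rho,-\rho)\otimes j_!f^t .$$

Take local coordinates $z,z_2,\dots,z_d$ on $X$ with $E=\{z=0\}$, and use the standard description of Hodge filtrations along a smooth divisor \cite{Sa2,SS}. The module $j_*f^t$ is generated by $z^\gamma$, where $\gamma\equiv t\pmod{\mathbb Z}$ and $-1\le\gamma<0$. The module $j_!f^t$ is generated by $z^\gamma$, where $\gamma\equiv t\pmod{\mathbb Z}$ and $-1<\gamma\le0$. In both cases the relations are $z\partial_z-\gamma,\partial_{z_2},\dots,\partial_{z_d}$, and the Hodge filtration is induced by the order filtration.

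Writing $C=T^*_XX\cup T^*_EX$, we obtain equivariant isomorphisms
$$\gr j_*f^t\cong\OO_X(E)\otimes\OO_C\quad(0\le t<1),\qquad\gr j_!f^t\cong\OO_C\quad(-1<t\le0).$$
These do not depend on $t$. The effect of a closed direct image on $\gr$ does not depend on the twist either. The lemma follows.
\end{proof}

\subsection{The general formula}

\begin{Prop}\label{stand}
Let $\mu\in\hR$ and $w,z\in W$, and let $\epsilon>0$ be small.

a) If $\mu-\epsilon\rho\in zA_0$, then $\gr\nabla^\mu_w\cong\psi(J_{wz}*J_z^{-1})$.

b) If $\mu+\epsilon\rho\in zA_0$, then $\gr\Delta^\mu_w\cong\psi(J_{wz}*J_z^{-1})$.
\end{Prop}

\begin{proof}
\emph{Step 1.} Let $w=s$ be the reflection in a simple root $\alpha$, and put $m=\ca(\mu)$. We prove (a) under the weaker assumption
\begin{equation}\label{stripa}
zA_0\subset\{n-1<\ca<n\},\qquad n=\lceil m\rceil .
\end{equation}
Since $G$ is simply connected, there is $\nu\in\Lambda$ with $\ca(\nu)=n$. Put $\mu'=\mu-\nu$ and $z'=t_{-\nu}z$. Then $-1<\ca(\mu')\le0$, and $z'A_0$ lies in the strip $\{-1<\ca<0\}$. By \eqref{twist} and Lemma \ref{rankone},
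$$\gr\nabla^\mu_s\cong\psi(J_{t_{s\nu}}*j_{s*}*J_{t_{-\nu}}).$$
By Lemma \ref{wak}(a,c),
$$J_{sz}*J_z^{-1}\cong J_{t_{s\nu}}*J_{sz'}*J_{z'}^{-1}*J_{t_{-\nu}}\cong J_{t_{s\nu}}*j_{s*}*J_{t_{-\nu}} .$$
This proves (a) for $w=s$.

Similarly we prove (b) under the assumption
\begin{equation}\label{stripb}
zA_0\subset\{n<\ca<n+1\},\qquad n=\lfloor m\rfloor .
\end{equation}
With $\nu,\mu',z'$ defined as before, we now have $0\le\ca(\mu')<1$, and it is $sz'A_0$ that lies in the strip $\{-1<\ca<0\}$. Lemma \ref{wak}(c) applied to $sz'$ gives $J_{sz'}*J_{z'}^{-1}\cong j_{s!}$. We conclude by the second half of Lemma \ref{rankone}.

\emph{Step 2.} Let $w=u\in W_f$, with reduced expression $u=s_k\cdots s_1$. Let $\alpha_i$ be the simple root of $s_i$, and put $u_i=s_i\cdots s_1$, $u_0=1$.

The root $u_{i-1}^{-1}\alpha_i$ is positive. So the value of $\ca_i$ at $u_{i-1}(\mu-\epsilon\rho)$ is slightly smaller than its value at $u_{i-1}\mu$. In case (a), the reflection $s_i$, the twist $u_{i-1}\mu$ and the alcove $u_{i-1}zA_0$ therefore satisfy \eqref{stripa}. By Step 1,
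$$\gr\nabla^{u_{i-1}\mu}_{s_i}\cong\psi(J_{u_iz}*J_{u_{i-1}z}^{-1}).$$
By Lemma \ref{conv} and induction on $k$, the sheaf $\gr\nabla^\mu_u$ is the composition of these kernels. The product telescopes to $\psi(J_{uz}*J_z^{-1})$. In case (b) the same argument applies with \eqref{stripb}.

\emph{Step 3.} For $w=t_\nu u$, apply \eqref{twist} and Lemma \ref{wak}(a).
\end{proof}

\section{The equivalence}\label{equiv}

We now prove Theorem \ref{main}. Fix $\kappa,x,y$ as in \eqref{xy}. The functor
$$\Theta(\FF)=\Psi(\JJ_x*\FF*J_y^{-1})$$
is an equivalence $D\to D^b(\Coh^G(St'))$. Using Proposition \ref{grbar}, define the triangulated functor
$$F=\Theta^{-1}\circ\grb:D^b(\CC^{\la,\mu})\to D .$$

\begin{Lem}\label{images}
For $w=xvy^{-1}$, $v\in W_\kappa$, we have $F(\nabla^\mu_w)\cong j_{v*}$ and $F(\Delta^\mu_w)\cong j_{v!}$.
\end{Lem}

\begin{proof}
For $v\in W_\kappa$, the closures of $xA_0$ and $xvA_0$ both contain $\la$. So every hyperplane separating these alcoves passes through $\la$. By \eqref{xy}, the alcove $xA_0$ lies on the negative side of all such hyperplanes. Thus $(x,xv)$ is ascending, and for the same reason so is $(y,yv)$. By Lemma \ref{wak}(b),
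\begin{equation}\label{local}
J_{xv}\cong J_x*j_{v*},\qquad J_{yv}\cong J_y*j_{v*}\qquad(v\in W_\kappa).
\end{equation}

Proposition \ref{stand}(a) with $z=y$ gives
$$\gr\nabla^\mu_w\cong\psi(J_{xv}*J_y^{-1})\cong\psi(J_x*j_{v*}*J_y^{-1}).$$

Let $w_\kappa$ be the longest element of the reflection subgroup of $W_\kappa$. The alcove $yw_\kappa A_0$ is opposite to $yA_0$ at $\mu$, so it contains $\mu+\epsilon\rho$. Proposition \ref{stand}(b) with $z=yw_\kappa$, together with \eqref{local}, gives
$$\gr\Delta^\mu_w\cong\psi\bigl(J_x*j_{vw_\kappa*}*j_{w_\kappa*}^{-1}*J_y^{-1}\bigr).$$
We have $\ell(v^{-1})+\ell(vw_\kappa)=\ell(w_\kappa)$, so $j_{w_\kappa*}\cong j_{v^{-1}*}*j_{vw_\kappa*}$. Hence
$$j_{vw_\kappa*}*j_{w_\kappa*}^{-1}\cong j_{v^{-1}*}^{-1}\cong j_{v!}.$$

In both formulas the left side is a sheaf. By (B1) and (B2), the right sides are therefore $\Theta(j_{v*})$ and $\Theta(j_{v!})$.
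\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the map
$$\Hom(\Delta^\mu_w,\nabla^\mu_{w'}[i])\to\Hom\bigl(F\Delta^\mu_w,F\nabla^\mu_{w'}[i]\bigr).$$
By \eqref{orth} and Lemma \ref{images}, both sides vanish unless $w=w'$ and $i=0$. In that case both are one-dimensional, and the map is nonzero because $\grb$ is faithful. So the map is always an isomorphism.

The standard objects generate $D^b(\CC^{\la,\mu})$ as a triangulated category, and so do the costandard objects. Hence $F$ is fully faithful. Its essential image is generated by the $j_{v!}$, $v\in W_\kappa$, so it consists of all complexes supported on $\bigcup_{v\in W_\kappa}\Fl_v$.

The functor $F$ sends standard and costandard objects to perverse sheaves. By the description of the $t$-structure in \S\ref{cat}, it is $t$-exact. It therefore restricts to an equivalence of hearts $\Upsilon:\CC^{\la,\mu}\to\PP_\kappa$.

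The module $L^\mu_w$ is the image of a nonzero map $\Delta^\mu_w\to\nabla^\mu_w$, so $\Upsilon(L^\mu_w)\cong IC_v$. Finally, \eqref{mainiso} follows from the definition of $F$ and the isomorphism $\grb M\cong\gr M$.
\end{proof}

For $\la=\mu=0$, the proof of Theorem \ref{conj} shows that $\Upsilon\cong\Sigma$.

\section{Further properties}\label{further}

\subsection{Proof of Corollary \ref{conseq}}
Part (a) is the full faithfulness of $F$.

For (b), let $F_\bullet$ be the Hodge filtration on $L$, and let $F'_\bullet$ be another filtration as in the statement. Both are good, so there is a least integer $k$ such that $F'_pL\subset F_{p+k}L$ for all $p$. By minimality of $k$, the induced morphism $\gr^{F'}L\to\gr^FL$ is nonzero.

Its source and target are both isomorphic to $\Psi(\FF_w)$, and $\End\Psi(\FF_w)=\End(IC_v)=\Ce$. So the morphism is an isomorphism. The filtrations are bounded below, hence $F'_p=F_{p+k}$ for all $p$.

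For (c) we use \cite[Theorem 1.3]{DV}: for a Hodge module on a flag variety with dominant real twist, the steps of the Hodge filtration have no higher cohomology. Applied to $G\times G$, this gives $\gr\Gamma(L)\cong R\Gamma(\gr L)$. Therefore
$$\Hom_G(V,\gr\Gamma(L))\cong R\Hom_{\Coh^G(St')}(V\otimes\OO,\gr L).$$
Now apply (B4) and Theorem \ref{main}. \qed

\subsection{Exactness}
The theorem transfers information in both directions. Part (a) below extends the exactness statement in (B4) from $W_f$ to every finite parabolic subgroup of $W$.

\begin{Cor}
a) For every $\FF\in\PP_\kappa$, the complex $\Psi(\JJ_x*\FF*J_y^{-1})$ is a Cohen--Macaulay sheaf of dimension $2\dim\BB$, or zero.

b) If $\la$ and $\mu$ are strictly dominant, then $\Psi^{-1}\circ\grb$ is an exact full embedding of $\CC^{\la,\mu}$ into the abelian category $\PP$ of perverse sheaves on $\Fl$.
\end{Cor}

\begin{proof}
a) For simple $\FF$ this sheaf is $\gr L^\mu_w$, which is Cohen--Macaulay of dimension $2\dim\BB$ by \cite[Lemme 5.1.13]{Sa1}. The property is preserved by extensions.

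b) All alcoves around $\la$ and $\mu$ lie in the dominant chamber, and $J_z\cong j_{z*}$ for such alcoves $zA_0$. By Proposition \ref{stand}, standard and costandard modules go to objects of the form $j_{wz*}*j_{z^{-1}!}$. These are perverse by (B1). So the functor is $t$-exact, and it is fully faithful because $F$ is.
\end{proof}

\subsection{Arbitrary Hodge modules on $\BB$}
The last consequence needs no equivariance of the module being acted on. It applies in particular to Harish-Chandra sheaves of any real form of $G$.

\begin{Cor}
Let $N$ be a mixed Hodge $\DD_\mu$-module on $\BB$, and let $w=xvy^{-1}$. For all $i$,
$$\gr H^i(L^\mu_w\star N)\cong H^i\bigl(\psi(J_x*IC_v*J_y^{-1})*\gr N\bigr).$$
\end{Cor}

\begin{proof}
Theorem \ref{main} and (B2) give $\gr L^\mu_w\cong\psi(J_x*IC_v*J_y^{-1})$. Apply Lemma \ref{conv}(a).
\end{proof}

\end{document}
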